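# Agnostic Multiclass Learning Without Logarithmic Factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sample complexity of agnostic multiclass classification up to universal constants. For every class with Natarajan dimension $d_N$ and DS dimension $d_{DS}$, it is
$$\Theta\Big(\frac{d_{DS}}{\varepsilon}+\frac{d_N+\log(1/\delta)}{\varepsilon^2}\Big).$$
One deterministic learner attains this bound and also has the optimal dependence on the error of the best hypothesis. We prove the corresponding leave-one-out bound as well, so agnostic PAC learning and transductive learning are equivalent up to constants for multiclass classification. All three results were previously known only up to polylogarithmic factors.

## 1. Introduction

### 1.1 Setting

Let $\mathcal Z=\mathcal X\times\mathcal Y$. We take $\mathcal X$ and $\mathcal Y$ countable, only to avoid questions of measurability. A *classifier* is a map $\mathcal X\to\mathcal Y$. A *class* $\mathcal H$ is a nonempty set of maps $\mathcal X\to\mathcal Y\cup\{\star\}$, where the prediction $\star$ is always wrong. The usual case, in which $\star$ never occurs, is called *total*.

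Write $\ell_g(x,y)=\mathbf 1\{g(x)\ne y\}$, $Q\phi=\int\phi\,dQ$ and $L_Q(g)=Q\ell_g$. For the data distribution $P$, put $L=L_P$ and $L^*=\inf_{h\in\mathcal H}L(h)$. For a finite list $S$ of examples, $\rho(S)$ is the least number of errors that a member of $\mathcal H$ makes on $S$.

The *trace* of $\mathcal H$ on $x_1,\dots,x_k$ is $\{(h(x_1),\dots,h(x_k)):h\in\mathcal H\}\cap\mathcal Y^k$.

- The *Natarajan dimension* $d_N$ [1] is the largest $k$ for which some trace contains a product of $k$ two-element sets.
- A *pseudo-cube* is a finite nonempty subset of $\mathcal Y^k$ in which every vector has, for every $i$, a neighbour differing from it exactly in coordinate $i$. The *DS dimension* $d_{DS}$ [2] is the largest $k$ for which some trace contains a pseudo-cube.

We assume $1\le d_N\le d_{DS}<\infty$. In upper bounds, a dimension equal to zero may be replaced by one.

### 1.2 Best previous results

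Brukhim, Carmon, Dinur, Moran and Yehudayoff [3] proved that finite DS dimension characterizes learnability, and that $d_{DS}$ can be arbitrarily larger than $d_N$. The agnostic sample complexity is $\Omega((d_N+\log(1/\delta))/\varepsilon^2)$ (see [4]) and $\Omega(d_{DS}/\varepsilon)$ [2, 5]. The best upper bounds are as follows.

- **Worst case.** The bound $\widetilde O(d_{DS}/\varepsilon+(d_N+\log(1/\delta))/\varepsilon^2)$ follows from the reduction of Cohen, Erez, Hanneke, Koren, Mansour, Moran and Zhang [6] and the realizable bound of Pabbaraju [7], which builds on [8].
- **Dependence on $L^*$.** For finite label sets, Li, Han, Jiang and Gao [9] obtained excess risk $\widetilde O(\sqrt{L^*d_N/n}+d_{DS}/n)$. Their bound has $d_N\log^3(en)$ in place of $d_N$ and $d_{DS}\log^2(en)$ in place of $d_{DS}$.
- **Transductive learning.** Dughmi, Kalayci and York [10] asked whether agnostic PAC learning and transductive learning are equivalent beyond binary classification. Dewasurendra [11] proved this for multiclass classification up to logarithmic factors.

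For two labels, bounds sharp up to constants are known. Mathiasen, Qian and Zhivotovskiy [12] obtained the optimal dependence on $L^*$ for total classes, and Zou [13] obtained the optimal worst-case rate for partial classes. Both proofs use the binary structure.

### 1.3 New results

Throughout, $C$ denotes a universal constant whose value may change from line to line.

**Theorem 1.** For every class $\mathcal H$ there is a deterministic learner, which knows neither $L^*$ nor $\delta$, with the following property. For every $P$, $n\ge1$ and $\delta\in(0,1)$, its output $\hat h$ on $n$ i.i.d. examples satisfies, with probability at least $1-\delta$,
$$L(\hat h)\le L^*+C\left(\sqrt{\frac{L^*\,(d_N+\log(1/\delta))}{n}}+\frac{d_{DS}+\log(1/\delta)}{n}\right).$$

A *leave-one-out rule* predicts each label $y_i$ of a list from all the instances and all the other labels.

**Theorem 2.** For every class $\mathcal H$ there is a randomized leave-one-out rule whose expected number of mistakes on every list $S$ is at most
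$$\rho(S)+C\big(\sqrt{\rho(S)\,d_N}+d_{DS}\big).$$

The *transductive sample complexity* is the least $n_0$ such that some rule makes at most $\rho(S)+\varepsilon|S|$ expected mistakes whenever $|S|\ge n_0$.

**Corollary 3.** Let $\mathcal H$ be total, and let $\varepsilon,\delta$ be below a universal constant. The agnostic PAC sample complexity and the transductive sample complexity of $\mathcal H$ are, respectively,
$$\Theta\Big(\frac{d_{DS}}\varepsilon+\frac{d_N+\log(1/\delta)}{\varepsilon^2}\Big)\qquad\text{and}\qquad\Theta\Big(\frac{d_{DS}}\varepsilon+\frac{d_N}{\varepsilon^2}\Big).$$

No term in Theorem 1 can be improved in general. The two dimension terms match the fixed-$L^*$ lower bound of [9], and the confidence terms are necessary already for two labels (see [12, eq. (1)]). Up to constants, Theorem 1 contains the main PAC bounds of [12] and [13], and our proof uses neither. Our constants are large, and we make no claim of computational efficiency.

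### 1.4 Method and credit

We use two ideas. The first has an analogue in Medarametla and Candès's work on distribution-free inference for conditional medians [14], and we adapt the second from that work.

The first is to **cover an unobserved target by covering the observed response**. They show that a prediction interval for $Y$ covers the conditional median, with at most twice the miscoverage. Our unobserved target is the prediction $h(X)$ of a best hypothesis. The response reveals it when $h$ is right, and only there must we cover it. For a classifier $g$ and a set-valued *menu* $\Lambda$, define
$$\operatorname{miss}_h(g)=P\big(h(X)=Y\ne g(X)\big),\qquad \operatorname{miss}_h(\Lambda)=P\big(h(X)=Y\notin\Lambda(X)\big).$$
In multiclass learning, this objective and the use of menus to separate the two dimensions are due to [6], where they are used at a single accuracy. We construct coverage at all dyadic accuracies and convert it to excess risk only at the end.

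The second idea, which [14] takes from Barber [15], is that **a distribution-free guarantee applies to resampling from a fixed list**. In [14] the list must be much longer than the square of the sample size. Our coverage guarantees lose only a constant factor on passing to a constant fraction of the list, so a list of linear length suffices. This gives Theorem 2.

Three steps remove the logarithms.

1. Menus of polynomial size are built at exactly the realizable sample cost (Proposition 8).
2. Inside the menus we build covers whose size does not depend on $n$ or $L^*$ (Proposition 9).
3. A stopped chaining argument selects a classifier using only these one-sided covers (Lemma 11).

We also borrow distance shells from Long [16], prefix voting from [17], subsample enumeration from [18], weighted majority from [19], boosting by majority from [20], and offset penalties from [21]. In the binary case, Zou [13] chains the one-sided covers of [22] by a different, coordinatewise construction.

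## 2. Tools

Besides the inequalities of Bernstein and Hoeffding, the upper bounds use two results from the literature. We regard a set $\mathcal W\subseteq\mathcal Y^m$ as a class on $\{1,\dots,m\}$.

**Fact A** ([7, Theorem 1], with the standard one-inclusion orientation [2]). If $\mathcal W\subseteq\mathcal Y^m$ has DS dimension at most $k$, then some deterministic leave-one-out rule makes at most $k$ mistakes on every $y\in\mathcal W$. The set $\mathcal Y$ may be infinite.

**Fact B** (Natarajan's lemma, in the form of [23]). If $\mathcal W\subseteq\mathcal Y^m$ has Natarajan dimension at most $v$ and uses at most $b$ labels in each coordinate, then $|\mathcal W|\le\sum_{i\le v}\binom mi b^{2i}$.

Let $\Lambda$ be a menu with $|\Lambda(x)|\le b$ for all $x$. Let $h_\Lambda(x)=h(x)$ if $h(x)\in\Lambda(x)$, and $h_\Lambda(x)=\star$ otherwise. The class $\mathcal H_\Lambda=\{h_\Lambda:h\in\mathcal H\}$ satisfies
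$$d_{DS}(\mathcal H_\Lambda)\le5d_N\log_2(2b).\tag{1}$$
Indeed, a pseudo-cube of dimension $m$ has at least $2^m$ elements, by induction on its slices. Fact B then gives $2^m\le(2b^2)^{d_N}(3/2)^m$, which implies (1).

Next, let $\xi_s\in\{0,1\}$ be a finite adapted sequence with conditional means $p_s$. Each of the inequalities
$$\sum\xi_s\le2\sum p_s+t,\qquad\qquad\sum p_s\le2\sum\xi_s+2t\tag{2}$$
holds with probability at least $1-e^{-t}$. This is Markov's inequality applied to $\exp(\sum\xi_s-(e-1)\sum p_s)$ and $\exp((1-1/e)\sum p_s-\sum\xi_s)$, both of which have mean at most one.

Finally, if a weighted plurality vote errs on an example, then voters of at least half the total weight err on it. All ties are broken by fixed orders.

## 3. Learning up to a constant factor

In this section $\mathcal H$ is any class of DS dimension at most $d$, where $d\ge1$.

**Lemma 4.** Some deterministic leave-one-out rule makes at most $300(d+\rho(S))$ mistakes on every list $S$.

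*Proof.* Fix the instances, and view $\rho$ as a function of the label vector. For an integer $K\ge0$ let $\mathcal W_K=\{y:\rho(y)\le K\}$. We first show that $\mathcal W_K$ has DS dimension at most $100(d+K)$.

Suppose that its projection on a set $I$ of $k$ coordinates contains a pseudo-cube. Draw $y$ uniformly from that pseudo-cube, and reveal it on an independent uniformly random subset $R\subseteq I$. A player predicts the remaining coordinates in increasing order, seeing each label after predicting it. Given all other coordinates, $y_i$ is uniform on at least two values. So every player makes at least $k/4$ mistakes in expectation.

Introduce one expert for each $O\subseteq I$ with $|O|\le K$. At coordinate $i$, it applies the rule of Fact A for the trace of $\mathcal H$ on $(R\setminus O)\cup\{i\}$. The number of experts is at most $32^K(1+1/32)^k$.

For each fixed $y$, there is such a set $O$ outside which $y$ agrees with a member of $\mathcal H$. This expert makes at most $K/2$ expected mistakes inside $O$. For $i\notin O$, consider the probability that $i\notin R$ and the expert errs at $i$. By the bijection $R\mapsto R\cup\{i\}$, it equals the probability that $i\in R$ and the rule for $R\setminus O$ errs at $i$. By Fact A these probabilities sum to at most $d$.

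Let the player take a weighted plurality of the experts, starting from unit weights. After each of its own mistakes, it halves the weights of the experts that erred. This multiplies the total weight by at most $3/4$. Comparing the total weight with that of the expert above, and taking expectations, gives
$$\frac k4\log\frac43\le\Big(d+\frac K2\Big)\log2+K\log32+\frac k{32}.$$
Since $\frac14\log\frac43-\frac1{32}>0.04$, we get $k\le100(d+K)$.

Now, to predict $y_i$, compute the value $\rho_i$ of $\rho$ on the list without example $i$, and use the rule of Fact A for $\mathcal W_{\rho_i+1}$. For fixed $y$, the index $\rho_i+1$ is either $\rho(y)$ or $\rho(y)+1$, and $y$ belongs to both corresponding sets. So there are at most $200(d+\rho(y))+100$ mistakes. ∎

**Lemma 5.** There are a universal constant $\kappa\ge1$ and a deterministic learner $\mathcal B$ with the following property. For all distributions $Q$, all $h\in\mathcal H$ and all $m,t\ge1$, a sample $S\sim Q^m$ satisfies, with probability at least $1-e^{-t}$,
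$$L_Q(\mathcal B(S))\le\kappa\Big(L_Q(h)+\frac{d+t}m\Big).$$

*Proof.* Define $\mathcal A(S)(x)$ as the plurality prediction of Lemma 4 at $x$, over all orderings of $S$ together with $x$. Then $\mathcal A$ is symmetric in $S$, and it makes at most $600(d+\rho)$ leave-one-out mistakes on any list.

The case $m=1$ is trivial. Otherwise let $k=\lfloor m/2\rfloor$, and for $k<s\le2k$ put $g_s=\mathcal A(Z_1,\dots,Z_{s-1})$ and $\xi_s=\ell_{g_s}(Z_s)$. Let $N$ be the number of errors of $h$ on $Z_1,\dots,Z_{2k}$.

Reveal the multiset of these examples, and then reveal $Z_{2k},Z_{2k-1},\dots$ in turn. By symmetry, $\xi_s$ has conditional mean at most $600(d+N)/k$ in this filtration. In the forward filtration it has conditional mean $L_Q(g_s)$. Three applications of (2) give, with probability at least $1-3e^{-t}$,
$$N\le4kL_Q(h)+t,\qquad\sum\xi_s\le1200(d+N)+t,\qquad\sum L_Q(g_s)\le2\sum\xi_s+2t.$$
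Let $\mathcal B(S)$ be the plurality of the $g_s$. Its error is at most $\frac2k\sum L_Q(g_s)$. Replacing $t$ by $t+2$ finishes the proof. ∎

The next lemma learns a realizable distribution $Q$ while keeping the error under $P$ small.

**Lemma 6.** Let $0<\tau\le2$, $0<\alpha\le1$, $t\ge1$ and $D=d+t$. Put $k=\lceil20\kappa D/\alpha\rceil$. There are an integer $u\le CD/(\alpha\tau)$ and a deterministic map $\mathcal B'$ with the following property. Suppose some $h\in\mathcal H$ has $L_Q(h)=0$ and $L_P(h)\le\tau$. For independent $T\sim Q^k$ and $U\sim P^u$, with probability at least $1-8e^{-t}$, the classifier $g=\mathcal B'(T,U)$ satisfies
$$L_Q(g)\le\alpha\qquad\text{and}\qquad L_P(g)\le8\kappa\tau.$$

*Proof.* Put $p=8\kappa\tau/\alpha$ and $u=\lceil(1+p)D/\tau\rceil$. Toss $u$ coins with heads probability $p/(1+p)$. Form a sequence by taking the next element of $T$ at each head and the next element of $U$ at each tail, and apply $\mathcal B$ to it. If $T$ runs out, return a fixed classifier.

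The expected number of heads is at most $9\kappa D/\alpha$. By (2), $T$ runs out with probability at most $e^{-t}$. If $T$ were infinite, the sequence would be i.i.d. from $(pQ+P)/(1+p)$. So by Lemma 5, with probability at least $1-2e^{-t}$, the output $g'$ satisfies
$$pL_Q(g')+L_P(g')\le\kappa\big(\tau+(1+p)D/u\big)\le2\kappa\tau.\tag{3}$$

By Markov's inequality, with probability at least $1-8e^{-t}$ over $(T,U)$, the coin outcomes satisfying (3) have total probability at least $3/4$. Let $g$ be the plurality over all coin outcomes, weighted by their probabilities. Wherever $g$ errs, outcomes that satisfy (3) and have total probability at least $1/4$ also err. Hence $pL_Q(g)+L_P(g)\le8\kappa\tau$, which gives both claims. ∎

## 4. Coverage at every scale

We will need samples from distributions that depend on the unknown comparator $h$. Such samples are hidden inside an ordinary sample, and we can enumerate the places where they may be.

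**Lemma 7.** Let $W\subseteq\mathcal Z$, let $k\ge1$ be an integer, and let $0<\eta\le\min(w,1)$. Draw $\lceil4k/\eta\rceil$ examples from $P$. Keep the first $\lceil11kw/\eta\rceil$ that lie in $W$, or all those in $W$ if there are fewer. Let $\mathcal T$ be the set of length-$k$ subsequences of the kept examples. Then $|\mathcal T|\le(33w/\eta)^k$.

Suppose also that $P(W)\le w$, and that $Q$ is a distribution supported on $W$ with $Q\le P/\eta$. Then for every $\mathcal E\subseteq\mathcal Z^k$,
$$\Pr(\mathcal T\cap\mathcal E=\emptyset)\le Q^k(\mathcal E^c)+2e^{-k}.$$

*Proof.* The size bound follows from $\binom Kk\le(eK/k)^k$ with $K\le12kw/\eta$.

Independently mark each example $z$ with probability $\eta Q(z)/P(z)$. Each draw is marked with probability $\eta$. In an infinite continuation of the sample, the first $k$ marked examples have law $Q^k$. By (2), except with probability $2e^{-k}$, at least $k$ of our examples are marked and at most $11kw/\eta$ lie in $W$. The first $k$ marked examples then form a member of $\mathcal T$. ∎

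From now on $d=d_{DS}$. In the next two propositions the procedure is given a classifier $f$ and a number $\tau\in(0,1]$. The bounds on sample size and output size hold unconditionally.

### 4.1 Menus

**Proposition 8.** Let $J,t\ge1$ be integers. From at most $C(d+t)2^J/\tau$ examples one can deterministically construct menus $\Lambda_1,\dots,\Lambda_J$ with $|\Lambda_j(x)|\le4^{j+7}$ and the following property. If $L(f)\le\tau$, then for each $h\in\mathcal H$, with probability at least $1-8e^{-t}$,
$$\operatorname{miss}_h(\Lambda_j)\le\tau2^{-j}\qquad\text{for all }j\le J.$$

*Proof.* Let $\eta_j=\tau2^{-j}$ and $\Lambda_0(x)=\{f(x)\}$, so that $\operatorname{miss}_h(\Lambda_0)\le\eta_0$. Stage $j$ uses fresh examples and the parameters
$$t_j=t+J-j,\qquad k=\lceil4\kappa(d+t_j)\rceil,\qquad\beta=2^{j+6}.$$

*Candidates.* Apply Lemma 7 with $W$ the error set of $f$, $w=\tau$ and $\eta=\eta_j$. Put $F=\{f\}\cup\{\mathcal B(T):T\in\mathcal T\}$. Then $|F|\le\beta^k$.

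*Merging the candidates.* Give each member of $F$ weight one, and process $m=\lceil24k/\eta_j\rceil$ further examples $(X_s,Y_s)$. Before example $s$, let $\Gamma_s(x)$ consist of $f(x)$ and all labels predicted at $x$ by at least a $\beta^{-2}$ fraction of the current weight. If $Y_s\notin\Gamma_s(X_s)$, multiply by $\beta$ the weight of every candidate that is right on this example.

Let $\Gamma(x)$ consist of the labels that belong to at least half of the sets $\Gamma_s(x)$, and put $\Lambda_j(x)=\Lambda_{j-1}(x)\cup\Gamma(x)$. Since $|\Gamma(x)|\le2(\beta^2+1)$, induction gives $|\Lambda_j(x)|\le4^{j+7}$.

*Coverage.* Suppose $\operatorname{miss}_h(\Lambda_{j-1})\le\eta_{j-1}$. We may assume this quantity exceeds $\eta_j$, since otherwise there is nothing to prove. Let $Q$ be $P$ conditioned on $h(X)=Y\notin\Lambda_{j-1}(X)$. Then $L_Q(h)=0$, $Q\le P/\eta_j$, and $Q$ is supported on $W$. By Lemmas 5 and 7, except with probability $3e^{-t_j}$, some $g\in F$ has $L_Q(g)\le1/4$. Fix such a $g$ before the merging step.

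An update occurs only when $f$ errs. By (2), except with probability $e^{-k}$, there are at most $2m\tau+k\le k\beta$ updates. Each multiplies the total weight by at most $1+1/\beta$. Let $M$ be the number of $s$ with $g(X_s)=Y_s\notin\Gamma_s(X_s)$. The final weight of $g$ is
$$\beta^M\le\beta^k(1+1/\beta)^{k\beta}\le\beta^{2k},$$
so $M\le2k$. By (2) again, except with probability $e^{-k}$, we have $\sum_s\operatorname{miss}_g(\Gamma_s)\le6k$. Hence $\operatorname{miss}_g(\Gamma)\le12k/m\le\eta_j/2$, and
$$\operatorname{miss}_h(\Lambda_j)\le\eta_{j-1}L_Q(g)+\operatorname{miss}_g(\Gamma)\le\eta_j.$$

The total failure probability is at most $\sum_j5e^{-t_j}\le8e^{-t}$. The total number of examples is at most $\sum_{j\le J}C(d+t+J-j)2^j/\tau\le C(d+t)2^J/\tau$. ∎

The large multiplier $\beta$ is what avoids a logarithm here: the count $M$ is of order $\log|F|/\log\beta$.

### 4.2 Covers whose size does not depend on the noise level

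**Proposition 9.** Let $\mathcal H'$ have DS dimension at most $d'$, where $d'\ge1$, and let $j,t\ge1$ be integers. From at most $C(d'+t)j^52^j/\tau$ examples one can deterministically construct a nonempty set $G$ of classifiers with
$$\log|G|\le C(d'+t)j^5$$
and the following property. If $L(f)\le\tau$ and $h\in\mathcal H'$ has $L(h)\le2\tau$, then with probability at least $1-e^{-t}$ some $g\in G$ has $\operatorname{miss}_h(g)\le\tau2^{-j}$.

*Proof.* Let $r\ge4$ be the least even integer with $64\kappa r2^{-r/2}\le2^{-j}$. Then $r\le Cj$. Put
$$\alpha=\frac1{2r^2},\qquad\eta=\frac{\tau2^{-j}}{4r},\qquad w=16\kappa r\tau.$$
Take $k$, $u$ and $\mathcal B'$ from Lemma 6 for the class $\mathcal H'$, with parameters $2\tau$, $\alpha$ and $t+r$.

*Construction.* We grow a tree of sequences of classifiers, starting from $g_1=f$. In round $i=2,\dots,r$, draw fresh samples $S_i$ and $U_i$ of sizes $\lceil4k/\eta\rceil$ and $u$. All nodes of that round share these samples.

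At a node $(g_1,\dots,g_{i-1})$, let $W$ be the set of examples on which at least one of these classifiers errs. Form $\mathcal T$ from $S_i$ and $W$ as in Lemma 7. The children of the node are obtained by appending any
$$g_i\in\{f\}\cup\{\mathcal B'(T,U_i):T\in\mathcal T\}.$$
Let $G$ consist of the plurality votes of the leaves $(g_1,\dots,g_r)$.

Since $k\le C(d'+t)j^3$ and $w/\eta=64\kappa r^22^j$, we have
$$\log|G|\le r\log\big(1+(33w/\eta)^k\big)\le C(d'+t)j^5.$$
The number of examples is at most $r(5k/\eta+u)\le C(d'+t)j^52^j/\tau$.

*A good branch.* Suppose $g_1,\dots,g_{i-1}$ have been chosen using only earlier rounds, and each has error at most $16\kappa\tau$. Then $P(W)\le w$.

For $1\le a<i$, let $E_{i,a}\subseteq W$ be the set where $h$ is right and exactly $a$ of $g_1,\dots,g_{i-1}$ err. Call it *heavy* if $P(E_{i,a})\ge\eta$. If no set is heavy, choose $g_i=f$. Otherwise let $Q$ be the average of the distributions $P(\cdot\mid E_{i,a})$ over the heavy sets. Then $L_Q(h)=0$, $Q\le P/\eta$, and $Q$ is supported on $W$.

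Apply Lemma 7 conditionally on $U_i$, and then Lemma 6. Except with probability $10e^{-t-r}$, some child has $L(g_i)\le16\kappa\tau$ and $L_Q(g_i)\le\alpha$. Choose it. Its conditional error on each heavy set is at most $r\alpha$. So in all cases, for every $1\le a<i$,
$$P(E_{i,a}\cap\{g_i\text{ errs}\})\le\frac{P(E_{i,a})}{2r}+\eta.\tag{4}$$
All rounds succeed except with probability $10re^{-t-r}\le e^{-t}$.

*The vote on this branch.* Let $q_a$ be the probability that $h$ is right and at least $a$ of $g_1,\dots,g_r$ err. Then $q_1\le w$ and $P(E_{i,a})\le q_a$. An example counted by $q_{a+1}$ receives its $(a+1)$st error in some round $i$, and then lies in $E_{i,a}$. Summing (4) over $i$ gives $q_{a+1}\le q_a/2+r\eta$. The plurality vote $g$ therefore satisfies
$$\operatorname{miss}_h(g)\le q_{r/2}\le2^{1-r/2}w+2r\eta\le\tau2^{-j}.\qquad∎$$

### 4.3 The hierarchy of covers

For a comparator $h$ and a sample size $m$, write
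$$\varepsilon_t=\sqrt{\frac{L(h)(d_N+t)}m}+\frac{d+t}m.$$

**Proposition 10.** Let $m\ge4$ and $t\ge1$ be integers. From $m$ examples one can deterministically construct $\tau\in(0,1]$, an integer $J\ge0$, and nonempty sets of classifiers $G_0=\{f\},G_1,\dots,G_J$ such that
$$\log|G_j|\le C(d_N+t)j^6,\qquad\text{and}\qquad\frac{(d_N+t)4^J}m\le\tau\quad\text{if }J\ge1.\tag{5}$$
For every $P$ and $h\in\mathcal H$, with probability at least $1-Ce^{-t}$, we have $\tau2^{-J}\le C\varepsilon_t$ and at least one of the following holds:

- **(a)** $L(f)\le L(h)/16$ and $t/m\le L(h)/32$;
- **(b)** for each $0\le j\le J$, some $g_j\in G_j$ has $\operatorname{miss}_h(g_j)\le2\tau2^{-j}$.

*Proof.* Use four blocks of size $m'=\lfloor m/4\rfloor$. Let $f$ be the output of $\mathcal B$ on the first block, and let $\hat L$ be its empirical error on the second. Put
$$\tau=\min\{1,\,32(\hat L+t/m')\}.$$
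For a sufficiently large universal constant $C_1\ge1$, let $J$ be the largest positive integer with
$$C_1(d+t)2^J\le\tau m'\qquad\text{and}\qquad C_1(d_N+t)4^J\le\tau m'.\tag{6}$$
If there is none, put $J=0$.

If $J\ge1$, run Proposition 8 on the third block. For each $1\le j\le J$, obtain $G_j$ by running Proposition 9 on part of the fourth block, with class $\mathcal H_{\Lambda_j}$ and confidence parameter $t+j$. By (1) we may take $d'=5d_N(2j+15)$. This gives (5). Since $\sum_{j\le J}j^62^j\le C4^J$, condition (6) ensures that both blocks are large enough.

By Lemma 5 and (2), except with probability $3e^{-t}$,
$$L(f)\le2(\hat L+t/m')\qquad\text{and}\qquad\tau\le C\big(L(h)+(d+t)/m\big).$$
In particular $L(f)\le\tau$. Since $J+1$ violates (6) and $d_N\le d$,
$$\tau2^{-J}\le C\frac{d+t}m+C\sqrt{\frac{\tau(d_N+t)}m}\le C\varepsilon_t.$$

If $L(h)>\tau$, then $\tau<1$, so $\tau=32(\hat L+t/m')$ and (a) holds.

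Suppose instead that $L(h)\le\tau$. Except with probability $8e^{-t}$, all the menus satisfy $\operatorname{miss}_h(\Lambda_j)\le\tau2^{-j}$. Then $h_j=h_{\Lambda_j}$ has $L(h_j)=L(h)+\operatorname{miss}_h(\Lambda_j)\le2\tau$. Except with further probability $\sum_{j\ge1}e^{-t-j}$, Proposition 9 provides $g_j\in G_j$ with
$$\operatorname{miss}_h(g_j)\le\operatorname{miss}_h(\Lambda_j)+\operatorname{miss}_{h_j}(g_j)\le2\tau2^{-j}.$$
Together with $g_0=f$, this is (b). ∎

## 5. From coverage to excess risk

We treat i.i.d. sampling and finite lists together. Call two random finite measures $(\mu,\nu)$ on $\mathcal Z$ an *$m$-pair* if, for every fixed $\phi:\mathcal Z\to\{-1,0,1\}$ and $b\ge1$, with probability at least $1-2e^{-b}$,
$$|\mu\phi-\nu\phi|\le2\sqrt{\frac{b\,(\mu+\nu)|\phi|}m}+\frac{2b}m.\tag{7}$$
The learner sees $\mu$ and is evaluated on $\nu$. We use two examples.

- $\mu$ is the empirical distribution of $m$ i.i.d. examples and $\nu=P$. Then (7) follows from Bernstein's inequality.
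- A fixed list is split by independent fair coins, and $\mu,\nu$ are the counting measures of the two parts, each divided by $m$. Then (7) follows from Hoeffding's inequality for random signs.

Ordinary chaining needs consecutive approximations to be close. Ours need not be, because they are unconstrained where $h$ errs. The remedy is the identity
$$\nu|\ell_g-\ell_h|=2\,\nu(h\text{ is right and }g\text{ errs})-(\nu\ell_g-\nu\ell_h).\tag{8}$$
It says that a classifier covering $h$ is either close to $h$ in loss or better than $h$. So we stop the chain as soon as it is at least as good as $h$.

**Lemma 11.** Fix $\tau$, $J$ and $G_0=\{f\},\dots,G_J$ satisfying (5), and let $(\mu,\nu)$ be an $m$-pair. One can select a classifier $\hat g$ using $\mu$ but not $\nu$ so that, with probability at least $1-4e^{-t}$,
$$\nu\ell_{\hat g}\le\nu\ell_h+C\tau2^{-J}$$
holds for every $h$ that satisfies at least one of the following:

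- **(a′)** $\nu\ell_f\le\nu\ell_h$;
- **(b′)** for each $0\le j\le J$, some $g_j\in G_j$ has $\nu(h\text{ is right and }g_j\text{ errs})\le32\tau2^{-j}$.

*Proof.* For $1\le j\le J$ put
$$\lambda_j=\tfrac19\,2^{j/2-J},\qquad b_j=t+j+\log(|G_j||G_{j-1}|),\qquad a_j=\frac{3b_j}{\lambda_jm}.$$
By (5), $a_j\le Cj^62^{-j/2}\tau2^{-J}$. Hence $A:=\sum_ja_j\le C\tau2^{-J}$.

A *chain* is a sequence $(g_0,\dots,g_k)$ with $0\le k\le J$ and $g_j\in G_j$. Write $\Delta_j=\ell_{g_j}-\ell_{g_{j-1}}$. Let $\hat g$ be the last element of a chain that minimizes
$$\sum_{j=1}^k\big(\mu\Delta_j+3\lambda_j\,\mu|\Delta_j|\big).$$

Apply (7) with $b=b_j$ to $\phi=\Delta_j$ and $\phi=|\Delta_j|$, for every $j$ and every pair in $G_{j-1}\times G_j$. By a union bound and the AM–GM inequality, with probability at least $1-4e^{-t}$ all these functions satisfy
$$|\mu\phi-\nu\phi|\le\lambda_j(x+y)+a_j,\qquad\text{where }x=\mu|\Delta_j|,\quad y=\nu|\Delta_j|.$$
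Since $\lambda_j\le1/9$, the case $\phi=|\Delta_j|$ gives $\max(x,y)\le2\min(x,y)+\frac32a_j$. The case $\phi=\Delta_j$ then gives $|\mu\Delta_j-\nu\Delta_j|\le3\lambda_j\min(x,y)+2a_j$. Consequently
$$\nu\Delta_j-2a_j\ \le\ \mu\Delta_j+3\lambda_j\mu|\Delta_j|\ \le\ \nu\Delta_j+9\lambda_j\nu|\Delta_j|+3a_j.$$
Sum the left inequality along the minimizing chain, and the right inequality along an arbitrary chain $(g_0,\dots,g_k)$. Both chains start at $f$, so
$$\nu\ell_{\hat g}\le\nu\ell_{g_k}+9\sum_{j=1}^k\lambda_j\nu|\Delta_j|+5A.\tag{9}$$

Under (a′), take $k=0$ in (9).

Under (b′), put $\theta_j=32\tau2^{-j}$ and $e_j=\nu\ell_{g_j}-\nu\ell_h$. Let $k$ be the first index with $e_k\le0$, or $k=J$ if there is none. In either case $e_k\le\theta_J$. If $k=0$, we are done by (9). Otherwise $e_j>0$ for all $j<k$, so (8) and the triangle inequality give
$$\nu|\Delta_j|\le6\theta_j\quad(1\le j<k),\qquad\qquad\nu|\Delta_k|\le6\theta_k-e_k.$$
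Substituting in (9),
$$\nu\ell_{\hat g}-\nu\ell_h\le(1-9\lambda_k)e_k+54\sum_{j=1}^k\lambda_j\theta_j+5A.$$
Since $0\le1-9\lambda_k\le1$, the first term is at most $\theta_J$. Also $\lambda_j\theta_j\le4\cdot2^{-j/2}\tau2^{-J}$. So the right side is at most $C\tau2^{-J}$. ∎

The last lemma removes the need to know $t$.

**Lemma 12.** Fix classifiers $\hat g_1,\dots,\hat g_n$, and let $(\mu',\nu')$ be an $m$-pair. Let $\hat h=\hat g_{\hat s}$, where $\hat s$ minimizes $\sqrt{\mu'\ell_{\hat g_s}}+3\sqrt{s/m}$. For each $t\in\{1,\dots,n\}$, with probability at least $1-2e^{-t}$,
$$\sqrt{\nu'\ell_{\hat h}}\le\sqrt{\min(\mu'\ell_{\hat g_t},\,\nu'\ell_{\hat g_t})}+11\sqrt{t/m}.$$

*Proof.* For $\phi\ge0$, (7) implies $|\sqrt{\mu'\phi}-\sqrt{\nu'\phi}|\le3\sqrt{b/m}$. This is immediate if $\sqrt{\mu'\phi}+\sqrt{\nu'\phi}\le2\sqrt{b/m}$. Otherwise it follows on dividing (7) by that sum.

Apply this to every $\ell_{\hat g_s}$ with $b=s+t$. The total failure probability is at most $2e^{-t}$. By the choice of $\hat s$,
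$$\sqrt{\nu'\ell_{\hat h}}\le\sqrt{\mu'\ell_{\hat h}}+3\sqrt{\hat s/m}+3\sqrt{t/m}\le\sqrt{\mu'\ell_{\hat g_t}}+6\sqrt{t/m}.$$
Finally, $\sqrt{\mu'\ell_{\hat g_t}}\le\sqrt{\nu'\ell_{\hat g_t}}+3\sqrt{2t/m}$. ∎

## 6. Proofs of the main results

### Proof of Theorem 1

We may assume $n\ge12$. Use three blocks of size $m=\lfloor n/3\rfloor$. For every $t\in\{1,\dots,n\}$, run Proposition 10 on the first block, and select $\hat g_t$ by Lemma 11 on the second. Then select $\hat h$ by Lemma 12 on the third. Here $\nu=\nu'=P$.

Fix $h\in\mathcal H$ with $L(h)\le L^*+1/n$, and fix $t\le n$. Condition (a) implies (a′), and (b) implies (b′). So with probability at least $1-C_2e^{-t}$, for a universal $C_2\ge1$,
$$L(\hat h)\le\Big(\sqrt{L(h)+C\varepsilon_t}+11\sqrt{t/m}\Big)^2\le L(h)+C\varepsilon_t.$$
The last step uses $t/m\le\varepsilon_t$ and $\sqrt{L(h)t/m}\le\varepsilon_t$. Take $t=\lceil\log(C_2/\delta)\rceil$. If this exceeds $n$, the claimed bound is trivial. ∎

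### Proof of Theorem 2

Let $S=(z_1,\dots,z_n)$. We may assume $n\ge32$. Put $m=\lfloor n/8\rfloor$, so that $8\le n/m\le16$. Let $P$ be the empirical distribution of $S$, and let $h$ attain $\rho=\rho(S)$. Thus $L(h)=\rho/n$.

Consider the following experiment.

1. Draw $m$ indices uniformly *with replacement*. The corresponding examples are i.i.d. from $P$. Run Proposition 10 on them for every $t\le n$. Let $U_0$ be the set of indices never drawn.
2. Split $U_0$ by fair coins into $V_1$ and $U_1$. Let $\mu,\nu$ be the counting measures of their examples, divided by $m$. Select each $\hat g_t$ by Lemma 11.
3. Split $U_1$ by fair coins into $V_2$ and $U_2$, with corresponding measures $\mu',\nu'$. Select $\hat h$ by Lemma 12.

The experiment reads no label indexed by $U_2$, and the law of the index sets does not depend on the data. To predict $y_i$, our rule runs the experiment conditioned on $i\in U_2$ and outputs $\hat h(x_i)$. (Conditioning on an omitted coordinate is also used in [12].)

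For every $i$, we have $\Pr(i\in U_2)=q:=\frac14(1-1/n)^m\ge\frac7{32}$ and $\Pr(i\in U_1)=2q$. Let $M$ be the expected total number of mistakes of the rule, and put $\Xi=2\nu'\ell_{\hat h}-\nu\ell_h$. In the unconditioned experiment,
$$\mathbb E\,\Xi=\frac{2q}m(M-\rho).\tag{10}$$

Fix $t\le n$. We check that the conclusion of Proposition 10 passes from $P$ to $\nu$.

Since $\nu\le(n/m)P\le16P$, condition (b) implies (b′).

Under (a), $f$ makes at most $\rho/16$ errors on the whole list, and $\rho\ge256t$. When $\rho\ge256t$, (2) gives both of the following except with probability $2e^{-t}$:

- at most $\rho/4+t\le\rho/2$ of the draws hit errors of $h$, so $U_0$ contains at least $\rho/2$ such errors;
- at least $\rho/8-t\ge\rho/16$ of these errors fall in $U_1$.

On this event, (a) implies (a′).

Hence, with probability at least $1-Ce^{-t}$, we have $\nu\ell_{\hat g_t}\le\nu\ell_h+C\varepsilon_t$ and the conclusion of Lemma 12 holds. Because $\mu'+\nu'=\nu$, the minimum in that lemma is at most $\nu\ell_{\hat g_t}/2$. Using also $\nu\ell_h\le16L(h)$, we get
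$$2\nu'\ell_{\hat h}\le\Big(\sqrt{\nu\ell_h+C\varepsilon_t}+11\sqrt{2t/m}\Big)^2\le\nu\ell_h+C\varepsilon_t.$$
Since $\varepsilon_t\le t\varepsilon_1$, this shows $\Pr(\Xi>Ct\varepsilon_1)\le Ce^{-t}$ for integers $1\le t\le n$. The same bound holds for $t>n$, because $\Xi\le32$ and $t\varepsilon_1\ge1$. Summing these tail bounds gives $\mathbb E\,\Xi\le C\varepsilon_1$. By (10),
$$M-\rho\le Cm\varepsilon_1\le C\big(\sqrt{\rho\,d_N}+d_{DS}\big).\qquad∎$$

### Proof of Corollary 3

The upper bounds follow from Theorems 1 and 2, using $L^*\le1$ and $\rho(S)\le|S|$. The PAC lower bound is the known one quoted in Section 1.2. For the transductive lower bound on lists of length $n$, we use two standard constructions.

First, take $k=\min(n,d_N)$ points whose trace contains a product of label pairs. Repeat them as evenly as possible, and label each copy independently and uniformly from its pair. Every rule makes at least $n/2$ expected mistakes. Some hypothesis predicts the majority label at each point, so $\mathbb E\rho\le n/2-c\sqrt{nk}$ for a universal $c>0$.

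Second, take $k=\min(n,d_{DS})$ points whose trace contains a pseudo-cube. Label them by a uniformly random element of it, and pad the list with copies of the last example. Then $\rho=0$, and each of the first $k-1$ labels is mispredicted with probability at least $1/2$.

So on some list, the expected number of mistakes exceeds $\rho$ by $\Omega(\min\{n,\sqrt{nd_N}+d_{DS}\})$. This gives the stated lower bound. ∎
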